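\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[hcentering,vcentering,total={5.9in,8.2in}]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\ol}{\overline}
\DeclareMathOperator\Id{Id}
\DeclareMathOperator\Homeo{Homeo}
\DeclareMathOperator\Map{Map}
\DeclareMathOperator\TOP{TOP}
\DeclareMathOperator\DIFF{DIFF}
\DeclareMathOperator\CAT{CAT}
\DeclareMathOperator\Wh{Wh}
\DeclareMathOperator\SU{SU}
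\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\aug{aug}
\DeclareMathOperator\sgn{sgn}
\DeclareMathOperator\Sym{Sym}
\DeclareMathOperator\pr{pr}

\title[Realisation of pseudo-isotopy obstructions]{Realisation and non-realisation of pseudo-isotopy obstructions for 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Galvin and Nonino showed that both Hatcher-Wagoner obstructions are realised by topological pseudo-isotopies of 4-manifolds with good fundamental group. We realise the second obstruction on every compact 4-manifold, and the first on $Y\times S^1$ and $Y\times I$ for every orientable 3-manifold $Y$. We also remove all the hypotheses on $Y$ from their theorem on homeomorphisms of $Y\times S^1$. We then show that the realisation theorem is false in the smooth category: it fails for $P\times S^1$, where $P$ is the Poincar\'e homology sphere. To do so we determine the Whitehead torsions of smooth $h$-cobordisms on $P\times I$. They form a subgroup of index two, so the realisation part of the $s$-cobordism theorem fails for smooth 4-manifolds.
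\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact, connected $\CAT$ manifold, where $\CAT$ is $\DIFF$ or $\TOP$. A \emph{pseudo-isotopy} of $X$ is a $\CAT$ automorphism of $X\times I$ that fixes $X\times\{0\}\cup\partial X\times I$, and we write $\cP^{\CAT}(X)$ for the group of these. Following Cerf \cite{Cerf}, Hatcher-Wagoner \cite{HW} and Igusa \cite{Igusa} computed $\pi_0\cP^{\DIFF}(X)$ in high dimensions by means of two surjective invariants
\[
\Sigma\colon \pi_0\cP^{\DIFF}(X)\to\Wh_2(\pi_1X),\qquad
\Theta\colon\ker\Sigma\to \Wh_1(\pi_1X;\Z/2\times\pi_2X)/\chi .
\]
Both are defined in dimension four. There Galvin and Nonino \cite{GN} constructed topological versions $\Sigma^{\TOP}$ and $\Theta^{\TOP}$, and proved that these are surjective when $\pi_1X$ is good in the sense of Freedman-Quinn. This paper asks whether the two restrictions, to good groups and to the topological category, are needed. We start with the first.

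\begin{thm}[Realisation]\label{thm:realisation}
Let $X$ be a compact, topological 4-manifold.
\begin{enumerate}[(i)]
\item The map $\Theta^{\TOP}$ is surjective, whatever the fundamental group of $X$.
\item The map $\Sigma^{\TOP}$ is surjective if $X$ is $Y\times S^1$ or $Y\times I$ for a compact, orientable 3-manifold $Y$. The same holds for connected sums of such manifolds and manifolds with good fundamental group.
\end{enumerate}
\end{thm}

The application in \cite[Theorem 1.5]{GN} is a homeomorphism of $Y\times S^1$ that is pseudo-isotopic but not isotopic to the identity. It requires $k_1(Y)=0$ and $\pi_1Y$ to be good and not ambivalent. All three hypotheses can be dropped, and one obtains infinitely many examples.

\begin{thm}\label{thm:homeos}
Let $Y$ be any compact 3-manifold. Then $\pi_0\Homeo(Y\times S^1,\partial)$ has a subgroup $K$, consisting of classes pseudo-isotopic to the identity, which surjects onto $\bigoplus_{k\geq1}\Z/2$. If $f\in K$ has non-zero image, then for every $m\geq 0$ the homeomorphism $f\times\Id_{D^m}$ is not isotopic to the identity, even if the boundary is allowed to move.
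\end{thm}

Our main result is that the second restriction is necessary. Let $G\subset\SU(2)$ be the binary icosahedral group and let $P=S^3/G$ be the Poincar\'e homology sphere. The group $G\times\Z$ is good, so $\Sigma^{\TOP}$ is surjective for $P\times S^1$.

\begin{thm}[Smooth non-realisation]\label{thm:smooth}
There is a surjection $\Wh_2(G\times\Z)\to\Z/2$ which vanishes on $\Sigma(F)$ for every smooth pseudo-isotopy $F$ of $P\times S^1$. In particular, $\Sigma$ is not surjective in dimension four.
\end{thm}

We deduce this from a complete solution of the corresponding problem for $h$-cobordisms on $P\times I$. All $h$-cobordisms are products over the boundary.

\begin{thm}[Smooth $h$-cobordisms]\label{thm:hcob}
Let $g\in G$ have order five, and let $\Wh^+(G)$ be the subgroup of $\Wh(G)\cong\Z^2$ generated by $2\Wh(G)$ and the unit $u=g+g^{-1}-1$. This subgroup has index two. An element of $\Wh(G)$ is the torsion of a smooth $h$-cobordism on $P\times I$ if and only if it lies in $\Wh^+(G)$.
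\end{thm}

This gives a negative answer to the question whether every torsion is realised by a smooth $h$-cobordism on a given compact 4-manifold \cite[Question 1.1]{KP}. It also produces homeomorphisms that cannot be smoothed.

\begin{thm}\label{thm:nonsmoothable}
There is a homeomorphism of $P\times S^1$ which is pseudo-isotopic to the identity but is not isotopic to any diffeomorphism.
\end{thm}

\begin{remark}
Two cases of the realisation problem are not settled here. We do not know whether $\Sigma^{\TOP}$ is surjective for every topological 4-manifold, or whether $\Theta$ is surjective for every smooth one.
\end{remark}

\subsection{Background}
Singh \cite{Singh} proved that every value of $\Sigma$ and $\Theta$ is realised smoothly after connected sum with copies of $S^2\times S^2$. Theorem~\ref{thm:smooth} shows that for $\Sigma$ these summands cannot be omitted. Singh also realised the $\pi_2$ part of $\Theta$ without stabilising, and Theorem~\ref{thm:realisation} is a short deduction from that result and \cite{GN}. According to the preprint \cite{OAI}, which we do not use, no group with a non-abelian free subgroup is good. Theorem~\ref{thm:realisation} therefore cannot be obtained by enlarging the class of good groups.

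Infinitely generated groups of pseudo-isotopically trivial mapping classes have been found by Budney-Gabai for $S^1\times D^3$ \cite{BG}, by Lin-Xie-Zhang for $Y\times I$ with $Y$ oriented and $\pi_1Y$ infinite \cite{LXZ}, and by Cha for many 4-manifolds containing a disc with a dual sphere in the boundary \cite{Cha}. Their invariants come from configuration spaces and from the Dax invariant. What is new in Theorem~\ref{thm:homeos} is that it covers every $Y$, and that the examples survive products with discs. They are analogues of the high-dimensional examples on tori due to Hatcher \cite{Hatcher} and Hsiang-Sharpe \cite{HS}.

Kupers and Powell \cite{KP} realised all torsions smoothly under certain conditions, for instance for finite cyclic groups. They also used work of Rothaus \cite{Rothaus} on 2-complexes to show that the standard construction of $h$-cobordisms cannot produce certain torsions. The homomorphism that cuts out $\Wh^+(G)$ is the sign of a determinant, as in Rothaus's work, and we use his unit to show that it is non-trivial. We show that this sign obstructs every smooth construction on $P\times I$.

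Finally, Galvin \cite{Galvin} found non-smoothable homeomorphisms homotopic to the identity, using the Casson-Sullivan invariant. That invariant vanishes on the homeomorphism in Theorem~\ref{thm:nonsmoothable}, since it is unchanged by pseudo-isotopy.

\subsection{Outline}
For Theorem~\ref{thm:realisation} we realise one generator at a time, inside a submanifold where realisation is known. For Theorem~\ref{thm:homeos} we implant pseudo-isotopies of $D^3\times S^1$ in $Y\times S^1$. After taking the product with the Hilbert cube, the indeterminacy in their invariants is controlled by loops of self-maps, and we remove it by comparing finite cyclic covers.

For Theorem~\ref{thm:hcob}, the far end $W$ of an $h$-cobordism on $P\times I$ is a homology cobordism from $P$ to itself with fundamental group $G$. The map it induces on instanton Floer cohomology counts a single flat connection for each generator. We compute the sign of this connection from the torsion. On the other hand, a relation of Fr{\o}yshov \cite{Froyshov} forces the sign to be positive. To pass to pseudo-isotopies of $P\times S^1$ we cut open the infinite cyclic cover, following an idea of Siebenmann \cite{Siebenmann}.

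\subsection{Organisation}
Section~\ref{sec:background} states the results on pseudo-isotopies that we use. Theorem~\ref{thm:realisation} is proved in Section~\ref{sec:realisation} and Theorem~\ref{thm:homeos} in Section~\ref{sec:homeos}. Section~\ref{sec:algebra} contains the algebra for Theorem~\ref{thm:hcob}, which is proved in Section~\ref{sec:hcob}. Section~\ref{sec:smooth} proves Theorems~\ref{thm:smooth} and~\ref{thm:nonsmoothable}.

\section{Background notions}\label{sec:background}

Manifolds are connected. The \emph{far end} of a pseudo-isotopy $F$ is its restriction $f$ to $X\times\{1\}$. The \emph{dual} of $F$ is $\ol F=(f^{-1}\times\Id)\,rFr$, where $r$ reflects $I$. Recall that $\Wh_1(\pi;\Gamma)$ is the quotient of $\Gamma[\pi]$ by $\Gamma\cdot1$ and by the conjugation action of $\pi$.

\subsection{The invariants in dimension four}

\begin{thm}[{\cite[Theorems 1.1 and 1.2, Propositions 1.3 and 8.3]{GN}}]\label{thm:GN}
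For compact topological 4-manifolds $X$, the homomorphisms $\Sigma^{\TOP}$ and $\Theta^{\TOP}$ have the following properties.
\begin{enumerate}[(a)]
\item They agree with $\Sigma$ and $\Theta$ on smooth pseudo-isotopies.
\item They are natural under extension by the identity from a codimension zero submanifold $N\subset\operatorname{int}X$ with connected boundary.
\item They are surjective if $\pi_1X$ is good, for example if it is virtually cyclic.
\item If $k_1(X)=0$ and $\Sigma^{\TOP}(F)=0$, then $\Theta^{\TOP}(\ol F)=\ol{\Theta^{\TOP}(F)}$. On $\Wh_1(\pi_1X;\Z/2)$ the involution is induced by $\gamma\mapsto\gamma^{-1}$.
\end{enumerate}
\end{thm}

\begin{thm}[{\cite[Theorem C]{Singh}}]\label{thm:Singh}
Let $N$ be a compact, smooth 4-manifold with $k_1(N)=0$. For all $\sigma\in\pi_2N$ and $\gamma\in\pi_1N$ there is a smooth pseudo-isotopy $F$ of $N$ with $\Sigma(F)=0$ and $\Theta(F)=(0,\sigma)\gamma$.
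\end{thm}

\subsection{Suspension}\label{sbs:suspension}
Let $J=[-1,1]$. Divide the square $J\times I$ into a U-shaped band $R\cong J\times I$, whose two ends lie on the top edge, and two discs $R_0$ and $R_1$ below and above it. Thus $R_i$ meets $R$ in the arc $J\times\{i\}\subset R$. The \emph{suspension} $S^+F\in\cP^{\CAT}(X\times J)$ of $F$ is the identity on $X\times R_0$, is $F\times\Id_J$ on $X\times R$, and is $f\times\Id$ on $X\times R_1$. Suspension preserves $\Sigma$ and $\Theta$ \cite{HW}.

For a smooth manifold $X$ of dimension at least seven there is an exact sequence \cite{HW,Igusa}
\begin{equation}\label{eq:HW}
\Wh_1(\pi_1X;\Z/2\times\pi_2X)\longrightarrow\pi_0\cP^{\DIFF}(X)\xrightarrow{\ \Sigma\ }\Wh_2(\pi_1X)\longrightarrow0 .
\end{equation}
In dimensions at least six the groups $\pi_0\cP(X)$ are the same in the smooth, PL and topological categories \cite[Theorems 6.1 and 6.2]{BL}. Put
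\[
\cC(X)=\varinjlim_m\pi_0\cP^{\TOP}(X\times J^m).
\]
The topological invariants are defined by suspending twice and then smoothing. So for a smooth 4-manifold $X$ they vanish on classes which are trivial in $\cC(X)$. The group $\cC(X)$ is a homotopy functor of $X$, and codimension zero inclusions induce extension by the identity \cite[\S1]{Hatcher}.

\subsection{Hilbert cube manifolds}
Let $Q$ be the Hilbert cube. For a compact space $M$, let $C(M)$ be the group of homeomorphisms of $M\times I$ that fix $M\times\{0\}$.

\begin{thm}\label{thm:Q}
Let $X$ be a compact PL manifold and let $M=X\times Q$.
\begin{enumerate}[(a)]
\item Taking the product with $\Id_Q$ induces an isomorphism $\cC(X)\to\pi_0C(M)$.
\item Let $e_s\colon M\to M\times I$, $s\in S^1$, be a sliced $Z$-embedding which is homotopic, as a loop of maps, to the constant loop at the inclusion of $M\times\{0\}$. Then there is a loop of homeomorphisms $\Psi_s$ of $M\times I$ with $\Psi_s(x,0)=e_s(x)$.
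\end{enumerate}
\end{thm}

Part (a) is Chapman's theorem \cite{Chapman}. Part (b) is a case of sliced $Z$-set unknotting \cite{CF,Ferry}. We apply it only to the restriction to $M\times\{0\}$ of a path of homeomorphisms of $M\times I$ whose endpoints lie in $C(M)$. Such a family is a sliced $Z$-embedding.

\section{Realisation for $\Theta^{\TOP}$ and $\Sigma^{\TOP}$}\label{sec:realisation}

\begin{proof}[Proof of Theorem~\ref{thm:realisation}]
Both invariants are homomorphisms, so it suffices to realise generators.

(i) The target is generated by the elements $(1,0)\gamma$ and $(0,\sigma)\gamma$, for $\gamma\in\pi_1X$ and $\sigma\in\pi_2X$. The complement $X_0$ of an interior point of $X$ has a smooth structure \cite[\S8.2]{FQ}, and it has the same $\pi_1$ and $\pi_2$ as $X$.

Represent $\gamma$ by a smoothly embedded circle in $X_0$, with tubular neighbourhood $N$. Then $\pi_1N=\Z$ is good and $\partial N$ is connected. Theorem~\ref{thm:GN}(c) realises $(1,0)\gamma$ on $N$, and Theorem~\ref{thm:GN}(b) then realises it on $X$.

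Next represent $(\gamma,\sigma)$ by a generic map $S^1\vee S^2\to X_0$, and let $N$ be a smooth regular neighbourhood of its image. Its boundary is connected, since the spine has codimension two. Its fundamental group is free, so $k_1(N)=0$. Theorem~\ref{thm:Singh} realises $(0,\sigma)\gamma$ smoothly on $N$, and Theorem~\ref{thm:GN}(a) and (b) realise it on $X$.

(ii) The group $\Wh_2$ of Hatcher-Wagoner agrees with Waldhausen's \cite{Loday}. If $C$ is trivial or infinite cyclic, then $\Z[C]$ is regular Noetherian, and \cite{Waldhausen} gives an exact sequence
\begin{equation}\label{eq:MV}
\Wh_2(A)\oplus\Wh_2(B)\longrightarrow\Wh_2(A*_CB)\longrightarrow\Wh(C)=0 .
\end{equation}
Let $X$ be $Y\times I$ or $Y\times S^1$, and let $C$ be $1$ or $\Z$ accordingly. Let $Y_1,\dots,Y_n$ be the prime summands of $Y$. By \eqref{eq:MV}, the images of the groups $\Wh_2(\pi_1Y_i\times C)$ generate $\Wh_2(\pi_1X)$.

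If $\pi_1Y_i$ is torsion-free, then $\Wh_2(\pi_1Y_i\times C)=0$. Indeed the Farrell-Jones conjecture holds for 3-manifold groups and passes to direct products \cite{BFL}. Otherwise $Y_i$ is closed with finite fundamental group, and the punctured manifold $Y_i^\circ$ embeds in the interior of $Y$. Then $N=Y_i^\circ\times[\frac13,\frac23]$ or $N=Y_i^\circ\times S^1$ lies in $X$, has connected boundary, and has the good fundamental group $\pi_1Y_i\times C$. So Theorem~\ref{thm:GN}(b) and (c) apply.

For a connected sum, apply \eqref{eq:MV} with $C=1$. The submanifolds $N$ above can be chosen to miss the balls used to form the sum. In a summand with good fundamental group, remove these balls, a boundary collar, and neighbourhoods of arcs joining the boundary components. This leaves a submanifold with connected boundary and the same fundamental group, and Theorem~\ref{thm:GN} applies again.
\end{proof}

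\section{Application to homeomorphisms of $Y^3\times S^1$}\label{sec:homeos}

Fix a ball in the interior of $Y$, and put $N=D^3\times S^1\subset X=Y\times S^1$ and $M=X\times Q$. We regard pseudo-isotopies of $N$ as elements of $C(M)$, by extending by the identity and multiplying by $\Id_Q$. Since $\Wh_2(\Z)=0$, Theorem~\ref{thm:GN} gives a surjection
\[
\Theta^{\TOP}\colon\pi_0\cP^{\TOP}(N)\longrightarrow\mathcal A:=\bigoplus_{k\neq0}\Z/2\cdot t^k,\qquad\ol{t^k}=t^{-k}.
\]
The inclusion $N\to X$ has a left homotopy inverse, so $\cC(N)\to\cC(X)$ is injective. By Theorem~\ref{thm:Q}(a), for $E\in\cP^{\TOP}(N)$ we obtain
\begin{equation}\label{eq:detect}
[E]=1\in\pi_0C(M)\quad\Longrightarrow\quad\Theta^{\TOP}(E)=0 .
\end{equation}

\subsection{Finite cyclic covers}
For $E\in\cP^{\TOP}(N)$, let $E_d\in\cP^{\TOP}(N)$ be its lift along the covering $z\mapsto z^d$ of $S^1$. The next lemma is a classical squeezing argument.

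\begin{lem}\label{lem:squeeze}
For all sufficiently large $d$, the class of $E_d$ in $\pi_0\cP^{\TOP}(N)$ is trivial.
\end{lem}

\begin{proof}
View $D^3\times I$ as the cone on $D^3\times\{0\}\cup S^2\times I$ with vertex $(0,1)$. Conjugate $E$ by the radial contraction of ratio $\lambda\in(0,1]$ and extend by the identity. This gives a path of pseudo-isotopies $E^\lambda$ with $E^1=E$, so $E_d$ is isotopic to $(E^{1/d})_d$. The latter moves points by $O(1/d)$ in both the $D^3\times I$ and the $S^1$ directions. For $d\geq2$ it is the identity on a fixed neighbourhood of $N\times\{0\}\cup\partial N\times I$. Local contractibility of homeomorphism groups \cite[Theorem 5.1]{EK} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:free}
If $E\in\cP^{\TOP}(N)$ is isotopic to the identity in the full group $\Homeo(M\times I)$, then $\Theta^{\TOP}(E)=0$.
\end{proposition}

\begin{proof}
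Let $\Pi$ be the group, under pointwise composition, of paths $\Phi_s$ in $\Homeo(M\times I)$ with $\Phi_0=\Id$ and $\Phi_1\in C(M)$. Such a path determines a class
\[
\ell(\Phi)=[\,s\mapsto\pr_M\circ\Phi_s|_{M\times\{0\}}\,]\in\pi_1(\Map(M,M),\Id).
\]
The map $\ell$ is a homomorphism, because the path $\Phi_s\Phi'_s$ is homotopic to $\Phi'_s$ followed by $\Phi_s\Phi'_1$. If $\ell(\Phi)=0$, then $\Phi_1$ is trivial in $\pi_0C(M)$. Indeed Theorem~\ref{thm:Q}(b) gives a loop $\Psi_s$ that agrees with $\Phi_s$ on $M\times\{0\}$, and $\Psi_0\Psi_s^{-1}\Phi_s$ is a path in $C(M)$ from $\Id$ to $\Phi_1$.

Let $\mathcal G$ be the monoid of self-maps of $Y\times Q$ and let $L\mathcal G$ be its free loop space. Then $\Map(M,M)=L\mathcal G\times\Map(M,S^1)$, so
\[
\pi_1(\Map(M,M),\Id)=\pi_1\mathcal G\oplus\pi_2\mathcal G\oplus\Z .
\]
Choose $\Phi\in\Pi$ with $\Phi_1=E$. After composing with a loop of rotations of $S^1$, we may assume that $\ell(\Phi)=(a,b,0)$. Lift $\Phi$ along $z\mapsto z^d$ to a path $\Phi^{(d)}$ starting at the identity. Since the last coordinate of $\ell(\Phi)$ vanishes, this path ends at $E_d$. On $L\mathcal G$, lifting is precomposition with $z\mapsto z^d$. Hence $\ell(\Phi^{(d)})=(a,db,0)$, and so
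\[
\ell(\Phi^{(d)})-(d-1)\,\ell(\Phi^{(2)})+(d-2)\,\ell(\Phi)=0 .
\]
It follows that $E_d\,E_2^{1-d}\,E^{d-2}$ is trivial in $\pi_0C(M)$. Take $d$ odd. As $2\mathcal A=0$, \eqref{eq:detect} gives $\Theta^{\TOP}(E)=\Theta^{\TOP}(E_d)$, which is zero for large $d$ by Lemma~\ref{lem:squeeze}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:homeos}}
Let $F\in\cP^{\TOP}(N)$ have far end $f$, and suppose that $f\times\Id_Q$ is isotopic to the identity of $M$. The reflection $r$ of $I\times Q$ is isotopic, by a half rotation, to the reflection of the first coordinate of $Q$. The latter commutes with $F$. Hence
\[
F\ol F^{\,-1}=F\,(rF^{-1}r)\,(f\times\Id)
\]
is isotopic to the identity in $\Homeo(M\times I)$. By Proposition~\ref{prop:free} and Theorem~\ref{thm:GN}(d), the element $\Theta^{\TOP}(F)$ lies in the subgroup $\mathcal A^{\mathrm{sym}}$ fixed by the involution.

Let $K$ be the image of $\pi_0\cP^{\TOP}(N)$ in $\pi_0\Homeo(X,\partial)$. By the above, $\Theta^{\TOP}$ descends to a surjection $K\to\mathcal A/\mathcal A^{\mathrm{sym}}\cong\bigoplus_{k\geq1}\Z/2$. It vanishes on $f$ whenever $f\times\Id_Q$ is isotopic to the identity. Since $D^m\times Q\cong Q$, this also proves the last assertion. \qed

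\section{The Whitehead group of the binary icosahedral group}\label{sec:algebra}

The group $G$ has nine conjugacy classes, each closed under inversion, and seven conjugacy classes of cyclic subgroups. So $\Wh(G)$ has rank two. Moreover $SK_1(\Z G)=0$, so $\Wh(G)\cong\Z^2$ and the standard involution on it is trivial; see \cite[Theorem 7.4, Corollary 7.5 and Chapter 14]{Oliver} and \cite[\S1]{KP}. The element $u=g+g^{-1}-1$ is a unit, with inverse $g^2+g^{-2}-1$.

Up to conjugacy there are two irreducible representations $\rho\colon G\to\SU(2)$, and both are faithful. Fix either one, and let $\Ad\rho$ be the adjoint representation on $\g=\mathfrak{su}(2)\cong\R^3$. Let $\aug\colon\Z G\to\Z$ be the augmentation.

\begin{definition}
For an invertible matrix $T$ over $\Z G$, put
\[
s(T)=\sgn\det(\Ad\rho(T))\cdot\det(\aug(T))\in\{\pm1\}.
\]
This is trivial on $\pm G$, so it defines a homomorphism $s\colon\Wh(G)\to\{\pm1\}$.
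\end{definition}

\begin{lem}\label{lem:algebra}
For either choice of $\rho$, the homomorphism $s$ is surjective with kernel $\Wh^+(G)$.
\end{lem}

\begin{proof}
Throughout, $\zeta$ is a primitive fifth root of unity. Note that $\zeta+\zeta^{-1}-1<0$ for every choice of $\zeta$.

We first prove surjectivity. Let $D=\langle g,h\mid g^5,h^2,(hg)^2\rangle$ be the dihedral subgroup of $G/\{\pm1\}\cong A_5$ containing the image of $g$. Rothaus's element of $\Z D$ (see \cite{Rothaus} and \cite[\S3]{KP}) is
\[
v=a+hb,\qquad a=-1+g-g^2+g^3+g^4,\qquad b=1-2g+g^2 .
\]
It is a unit, since $(a+hb)(\ol a-hb)=a\ol a-b\ol b=g+g^{-1}-1$. It maps to $1$ in $\Z[D/\langle g\rangle]$. As a representation of $D$, $\Ad\rho$ is the sum of a faithful plane representation and the sign representation. So $v$ has augmentation $1$, and its determinant in $\Ad\rho$ is $\zeta+\zeta^{-1}-1<0$.

Let $\widetilde D\subset G$ be the preimage of $D$, with central involution $z$. The ring $\Z\widetilde D$ is the pullback of the surjections $\Z D\to\F_2D\leftarrow\Z\widetilde D/(z+1)$. By \cite[Theorem 3.3]{Milnor} the sequence
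\[
K_1(\Z\widetilde D)\longrightarrow K_1(\Z D)\oplus K_1(\Z\widetilde D/(z+1))\longrightarrow K_1(\F_2D)
\]
is exact. We have $\F_2D\cong\F_2[D/\langle g\rangle]\times M_2(\F_4)$. The unit $v$ is trivial in the first factor, and $K_1$ of the second has order three. So $(v^3,1)$ lifts to $K_1(\Z\widetilde D)$. The image of this lift in $\Wh(G)$ has $s=-1$.

Next, $s(u)=\sgn\big((\zeta+\zeta^{-1}-1)^2\big)=1$, so $\Wh^+(G)\subset\ker s$. Since $2\Wh(G)$ has index four, it remains to show that $u\notin2\Wh(G)$.

For $w\in K_1(\Z G)$, let $d_k(w)$ be the determinant of $w$ in the complex representation $\Sym^k\rho$. It is a unit in the ring of integers of the character field. For odd $k$ the representation is quaternionic, so $d_k(w)>0$. The characters of $\Sym^3\rho$ and $\Sym^5\rho$ are rational, whence $d_3(w)=d_5(w)=1$. Now realise $\rho$ over a number field and reduce modulo a prime $\mathfrak p$ above $5$. In characteristic five, the subspace $\langle x^5,y^5\rangle$ of $\Sym^5$ is the Frobenius twist of $\Sym^1$, and the quotient is $\Sym^3$. So $d_5(w)\equiv d_1(w)^5d_3(w)$, and therefore
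\[
d_1(w)\equiv1\pmod{\mathfrak p}.
\]
If $u\in2\Wh(G)$, then $u=\pm w^2$ in $K_1(\Z G)$ for some $w$, because $G$ is perfect. Since $d_1(u)=(\zeta+\zeta^{-1}-1)^2$ and $d_1(w)>0$, we get $d_1(w)=1-\zeta-\zeta^{-1}\equiv-1\pmod{\mathfrak p}$. This is a contradiction.
\end{proof}

\section{Smooth $h$-cobordisms on $P\times I$}\label{sec:hcob}

Orient $P$ as the Brieskorn sphere $\Sigma(2,3,5)$. We call a smooth, compact, oriented cobordism $V$ from $P$ to $P$ \emph{admissible} if both boundary inclusions induce isomorphisms on fundamental groups, and these isomorphisms agree up to conjugation. Then $H_1(V;\Z)=0$, and an irreducible representation $\rho\colon G\to\SU(2)$ determines a flat connection $A_V$ on $V$. Up to gauge equivalence this is the only flat connection that restricts to $\rho$ on the ends. We write $\theta$ for trivial connections.

\subsection{The sign of a flat connection}
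We recall how instanton moduli spaces are oriented; see \cite[\S3]{Don87} and \cite[\S\S3.3 and 5.4]{Don02}.

Let $\g_\rho$ be the local system given by $\Ad\rho$, and let $\g$ also denote the trivial local system. For both systems, $H^1(V)$, $H^1(P)$ and $H^2(P)$ vanish, since $G$ is finite. So the intersection forms on $H^2(V;\g_\rho)$ and $H^2(V;\g)$ are non-degenerate. The maximal positive subspaces of such a form make up a contractible space, so their orientations are canonically identified. Let $\Lambda_\rho(V)$ and $\Lambda_\theta(V)$ be the resulting two-element sets of orientations. For the zero vector space this set is $\{\pm1\}$.

Attach cylindrical ends to $V$. For a connection $A$ with flat limits put $D_A=d_A^*\oplus d_A^+$. On ends with trivial limit use the weight $e^{\epsilon t}$, where $\epsilon>0$ is small and $t$ increases from the incoming to the outgoing end. Then $D_{A_V}$ and $D_\theta$ are injective, and their cokernels are the spaces $\cH^+(V;\g_\rho)$ and $\cH^+(V;\g)$ of self-dual $L^2$ harmonic forms. So $\Lambda_\rho(V)$ and $\Lambda_\theta(V)$ are the sets of orientations of the lines $\det D_{A_V}$ and $\det D_\theta$.

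We use two standard facts (see the references above and \cite[\S\S7.1--7.2]{DK}).
\begin{enumerate}[(O1)]
\item The determinant line bundle is orientable over each space of connections modulo gauge.
\item Gluing along a long neck identifies the determinant line of the glued operator with the tensor product of the determinant lines of the pieces, up to a positive factor. This identification is continuous in compact families. Gluings along disjoint necks commute, up to signs that depend only on the indices.
\end{enumerate}

Fix a connection $B$ on $\R\times P$ with limit $\rho$ at $-\infty$ and $\theta$ at $+\infty$. The glued connections $A_V\#B$ and $B\#\theta$ on $V$ have the same limits and the same relative Chern number. After a gauge transformation they are therefore joined by a path, and we obtain
\begin{equation}\label{eq:transport}
\det D_{A_V}\otimes\det D_B\cong\det D_{A_V\#B}\cong\det D_{B\#\theta}\cong\det D_B\otimes\det D_\theta .
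\end{equation}
Cancelling $\det D_B$ gives a bijection
\[
c_V\colon\Lambda_\rho(V)\longrightarrow\Lambda_\theta(V),
\]
which is independent of the path and of the metric.

If $W$ is an admissible homology cobordism, then $\chi(W)=0$ and both second cohomology groups vanish. So $c_W$ is a sign. By the definition of the orientations in Floer theory, it is the sign with which the regular point $A_W$ is counted.

\begin{proposition}\label{prop:floer}
For at least one of the two representations $\rho$, every admissible homology cobordism $W$ has $c_W=1$.
\end{proposition}

\begin{proof}
The Floer complex of $P$ is generated by the two irreducible flat connections. They are non-degenerate and their degrees differ by four \cite{FS}, so the differential vanishes. Fr{\o}yshov defines $\delta_0\colon HF^4(P;\mathbb Q)\to\mathbb Q$ and $\delta_0'\in HF^1(P;\mathbb Q)$ by counting instantons on $\R\times P$ with one trivial limit. His invariant $h$ vanishes if both are zero, and $h(P)=1$ \cite[Theorem 3 and \S3.3]{Froyshov}. So one of them is non-zero. Let $\rho$ be the generator in the corresponding degree.

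A negative definite cobordism $W$ between homology spheres with $H_1(W;\Z)=0$ satisfies $\delta_0W^*=\delta_0$ and $W^*\delta'_0=\delta'_0$ \cite[Theorem 7]{Froyshov}. This includes homology cobordisms. Hence $W^*\rho=\rho$.

The coefficient of $\rho$ in $W^*\rho$ is the signed count of the zero-dimensional moduli space on $W$ with both limits $\rho$. Since $D_{A_W}$ has index zero, this is the moduli space of energy zero. It therefore consists of the single regular point $A_W$. By compactness, a sufficiently small perturbation does not change the count. So $W^*\rho=c_W\rho$.
\end{proof}

From now on $\rho$ is a representation as in Proposition~\ref{prop:floer}.

\subsection{Signs and Whitehead torsion}
Let $S=\#^n(S^2\times S^2)$, let $W$ be an admissible homology cobordism, and let $V=W\#S$. An oriented orthonormal parallel frame of $\g_\rho$ over the punctured summand $S^\circ$ gives an isometry
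\[
\iota\colon H^2(V;\g_\rho)\cong H^2(S;\R)\otimes\g\cong H^2(V;\g).
\]

\begin{lem}\label{lem:sum}
There is a sign $\kappa_n$, independent of $W$, such that $c_{W\#S}=\kappa_n\,c_W\,\iota_*$.
\end{lem}

\begin{proof}
Choose the gauge and the path in \eqref{eq:transport} for $W$ so that all connections involved are product connections on the ball where the sum is formed. This is possible because the endpoints are flat there, and the condition defines an affine subspace. Each such connection $A$ extends trivially over $S^\circ$ to a connection $A'$ on $V$. Stretching the neck $S^3$ gives an isomorphism
\begin{equation}\label{eq:glue}
\det D_{A'}\cong\det D_A\otimes\det(\cH^+(S)\otimes\g)^* .
\end{equation}
By (O2), it is continuous along the path and commutes with gluing on $B$ at either end. So \eqref{eq:transport} for $V$ is \eqref{eq:transport} for $W$ tensored with the identity of $\det(\cH^+(S)\otimes\g)^*$, up to a sign $\kappa_n$ that depends only on $n$ and the index of $D_B$.

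It remains to identify \eqref{eq:glue} when $A$ is $A_W$ or $\theta$. In these cases $D_A$ is invertible. So \eqref{eq:glue} is induced by cutting off a form $\omega\in\cH^+(S)\otimes\g$ in the neck and projecting to the cokernel of $D_{A'}$. Write $\omega=d\xi$ in the neck and cut off $\xi$. We may then take the cut-off form to be the self-dual part of a closed form which is supported in $S^\circ$ and represents $[\omega]$. Its projection to the cokernel is the $\cH^+$-component of the class $[\omega]$ in the cohomology of $V$. Projection between maximal positive subspaces induces the canonical identification of their orientations. Thus the identity of $\det(\cH^+(S)\otimes\g)^*$ corresponds to $\iota_*$.
\end{proof}

Let $H=H^+\oplus H^-$ be a real vector space with a non-degenerate symmetric form of signature zero, split orthogonally into definite parts. A Lagrangian projects isomorphically to $H^+$, so an ordered basis of a Lagrangian determines an orientation of $H^+$.

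\begin{lem}\label{lem:lagrangian}
Let $(a_i)$ and $(b_j)$ be bases of two transverse Lagrangians. The orientations they determine differ by $\sgn\det(a_i\cdot b_j)$.
\end{lem}

\begin{proof}
The Lagrangians are the graphs of maps $U,U'\colon H^+\to H^-$ which are isometries once the sign of the form on $H^-$ is reversed. A change of basis affects both signs in the same way. So we may take $a_i=e_i+Ue_i$ and $b_j=e_j+U'e_j$ for an orthonormal basis $(e_i)$ of $H^+$. The two orientations then agree, and the matrix $(a_i\cdot b_j)$ is $1-U^{-1}U'$. The eigenvalues of the orthogonal map $U^{-1}U'$ lie on the unit circle, and none equals $1$ by transversality. Hence the determinant is positive.
\end{proof}

\begin{proposition}\label{prop:sign}
Let $Z$ be a smooth $h$-cobordism from $W_0=P\times I$ to $W_1$, with torsion $\tau$. Then $W_1$ is an admissible homology cobordism and $c_{W_1}=s(\tau)\,c_{W_0}$.
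\end{proposition}

\begin{proof}
The first claim holds because $W_1$ is homotopy equivalent to $W_0$ relative to the boundary. By handle trading, $Z$ has a handle decomposition on $W_0$ with $n$ handles of index two, $n$ handles of index three, and no others. Let $V$ be the middle level. It is admissible, and it contains the attaching spheres $a_1,\dots,a_n$ of the 3-handles and the belt spheres $b_1,\dots,b_n$ of the 2-handles. Their equivariant intersection matrix $T$ represents $\pm\tau$.

The 2-handles are attached along null-homotopic circles, and $Z\simeq P$ is spin. So $V\cong W_0\#S$ relative to the boundary, with the $b_j$ lying in $S^\circ$. Turning $Z$ upside down gives $V\cong W_1\#S$, with the $a_i$ lying in $S^\circ$.

Decorate the $b_j$ with the three vectors of the frame of $\g_\rho$ used for the first decomposition, and take Poincar\'e duals. Since the $b_j$ are disjoint and framed, this gives a basis of a Lagrangian in the $6n$-dimensional space $H^2(V;\g_\rho)$. Let $o_b^\rho\in\Lambda_\rho(V)$ be the orientation it determines. Define $o_b^\theta\in\Lambda_\theta(V)$ in the same way, and define $o_a^\rho$ and $o_a^\theta$ using the second decomposition. Applying Lemma~\ref{lem:sum} to each decomposition gives
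\[
c_V(o_b^\rho)=\kappa_n\,c_{W_0}\,o_b^\theta,\qquad c_V(o_a^\rho)=\kappa_n\,c_{W_1}\,o_a^\theta .
\]
The two bases pair by the matrix $\Ad\rho(T)$ in $H^2(V;\g_\rho)$, and by $\aug(T)\otimes\Id_3$ in $H^2(V;\g)$. So Lemma~\ref{lem:lagrangian} gives
\[
o_a^\rho=\sgn\det(\Ad\rho(T))\,o_b^\rho,\qquad o_a^\theta=\det(\aug(T))^3\,o_b^\theta .
\]
These four equations give $c_{W_1}=s(T)\,c_{W_0}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:hcob}}\label{sbs:proof_hcob}
By Lemma~\ref{lem:algebra}, the subgroup $\Wh^+(G)=\ker s$ has index two. By Propositions~\ref{prop:floer} and~\ref{prop:sign}, it contains the torsion of every smooth $h$-cobordism on $P\times I$.

For the converse, consider smooth $h$-cobordisms $Z$ on $P\times I$ whose whole boundary is identified with $\partial(P\times I^2)$. Let $\mathcal M$ be the set of these up to diffeomorphism relative to the boundary. Gluing side by side, along the first $I$ coordinate, makes $\mathcal M$ a monoid, and torsion is a homomorphism $\mathcal M\to\Wh(G)$. The following lemma completes the proof.

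\begin{lem}\label{lem:inertial}
The monoid $\mathcal M$ is a group, and its image in $\Wh(G)$ contains $\Wh^+(G)$.
\end{lem}

\begin{proof}
Let $\ol Z$ be the mirror image of $Z$ in the first $I$ coordinate. After rearranging corners, $Z\times[0,1]$ is a 6-dimensional $h$-cobordism from $P\times I^2$ to $Z\ol Z$. Choose an $h$-cobordism on $P\times I^2$ with the opposite torsion, and call its far end $Z''$. Glue the two $h$-cobordisms side by side. The $s$-cobordism theorem shows that $Z\ol ZZ''$ is trivial in $\mathcal M$. So every element has a right inverse, and $\mathcal M$ is a group.

Let $\psi$ be a square matrix over $\Z G$ such that $\lambda=\psi-\psi^*$ is invertible. Wall realisation \cite[Theorem 5.8]{Wall}, applied to this quadratic form, gives a smooth 5-manifold $Z$ with a homotopy equivalence $Z\to P\times I^2$. This map is a diffeomorphism on the boundary and has torsion $\pm[\lambda]$; see \cite[\S4]{Shaneson} for forms that are not simple. So $Z\in\mathcal M$, and $[\lambda]$ lies in the image of $\mathcal M$. Take
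\[
\psi=\begin{pmatrix}0&T\\0&0\end{pmatrix}\qquad\text{and}\qquad\psi=\begin{pmatrix}g&1\\0&g\end{pmatrix},
\]
where $T$ is any invertible matrix. In the first case $[\lambda]=[T]+[T^*]=2[T]$. In the second, $[\lambda]$ is the class of $(g-g^{-1})^2+1=u^{-1}$. These classes generate $\Wh^+(G)$.
\end{proof}

\section{Non-realisation for $\Sigma$}\label{sec:smooth}

\subsection{The torsion of a pseudo-isotopy of $M\times S^1$}
In this section $M$ is a compact $\CAT$ manifold and $S^1=\R/\Z$. The following invariant goes back to Siebenmann \cite{Siebenmann}. We prove the properties that we need.

\begin{definition}
Let $F\in\cP^{\CAT}(M\times S^1)$, and let $\widetilde F$ be the lift to $M\times\R\times I$ which is the identity on the bottom. Put $M_x=M\times\{x\}\times I$. For a large integer $k$, let $Z(F)$ be the compact region between $\widetilde F(M_0)$ and $M_k$. Define
\[
\beta(F)=\tau(Z(F),M_k)\in\Wh(\pi_1M).
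\]
\end{definition}

The region $Z(F)$ is an invertible cobordism between the two walls, and hence an $h$-cobordism. The same is true of its top face $W(F)=Z(F)\cap(M\times\R\times\{1\})$. It follows that $Z(F)$ is also an $h$-cobordism from its bottom face $M\times[0,k]$ to $W(F)$, again with torsion $\beta(F)$.

\begin{lem}\label{lem:beta}
The map $\beta\colon\pi_0\cP^{\CAT}(M\times S^1)\to\Wh(\pi_1M)$ is a well-defined homomorphism, and $\beta(S^+F)=\beta(F)$.
\end{lem}

\begin{proof}
Increasing $k$ adds a collar. An isotopy of $F$ does not change the pair $(Z(F),M_k)$, by isotopy extension. The region $Z(FF')$ is the union of $\widetilde F(Z(F'))$ and a translate of $Z(F)$, so $\beta$ is additive. Finally, in the notation of Section~\ref{sbs:suspension},
\[
Z(S^+F)=(M\times[0,k]\times R_0)\cup(Z(F)\times J)\cup(W(F)\times R_1).
\]
Each disc $R_i$ collapses to the arc $J\times\{i\}$. So $Z(S^+F)$ and its right-hand wall collapse to $Z(F)\times J$ and $M_k\times J$, and the torsions agree.
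\end{proof}

\begin{lem}\label{lem:wrap}
Let $Z$ and $Z'$ be $\CAT$ $h$-cobordisms on $M\times I$. Suppose that both side-by-side unions $ZZ'$ and $Z'Z$ are products, relative to the bottom and sides. Then the torsion of $Z$ is $\beta(F)$ for some $F\in\cP^{\CAT}(M\times S^1)$.
\end{lem}

\begin{proof}
Place $Z$ over $M\times[0,\frac12]$ and $Z'$ over $M\times[\frac12,1]$, and glue them along both walls. This gives an $h$-cobordism $U$ on $M\times S^1$. The two product structures give isomorphisms $\varphi_0,\varphi_{1/2}\colon U\to M\times S^1\times I$ relative to the bottom and to $\partial M\times S^1\times I$, such that $\varphi_x$ takes the wall over $x$ to $M_x$. Put $F=\varphi_{1/2}\varphi_0^{-1}$. The region between $\widetilde F(M_0)$ and $M_{1/2}$ is a lift of $\varphi_{1/2}(Z)$.
\end{proof}

\begin{proposition}\label{prop:image}
The homomorphism $\beta$ maps both $\pi_0\cP^{\DIFF}(P\times J^3\times S^1)$ and $\pi_0\cP^{\TOP}(P\times S^1)$ onto $\Wh(G)$. The image of $\pi_0\cP^{\DIFF}(P\times S^1)$ is exactly $\Wh^+(G)$.
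\end{proposition}

\begin{proof}
In the first two cases, apply Lemma~\ref{lem:wrap} to $h$-cobordisms with torsions $\tau$ and $-\tau$. In the first case these exist, and their unions are products, by the high-dimensional $s$-cobordism theorem. In the second case the same holds because $G$ is good; see \cite[Theorem 3.5]{KPR} and \cite[Theorem 7.1A]{FQ}.

If $F$ is a smooth pseudo-isotopy of $P\times S^1$, then $Z(F)$ is a smooth $h$-cobordism on $P\times[0,k]$. So $\beta(F)\in\Wh^+(G)$ by Theorem~\ref{thm:hcob}. Every element of $\Wh^+(G)$ occurs, by Lemmas~\ref{lem:inertial} and~\ref{lem:wrap}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:smooth}}
Consider the 7-manifold $P\times J^3\times S^1$. Its second homotopy group vanishes. By \eqref{eq:HW}, the map $\Sigma$ for this manifold is surjective, and its kernel is annihilated by $2$. Since $\Wh(G)$ is torsion-free, $\beta$ vanishes on this kernel. So $\beta=b\circ\Sigma$ for a homomorphism
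\[
b\colon\Wh_2(G\times\Z)\longrightarrow\Wh(G),
\]
which is surjective by Proposition~\ref{prop:image}. By Lemma~\ref{lem:algebra}, $s\circ b$ is a surjection onto $\{\pm1\}$.

Now let $F$ be a smooth pseudo-isotopy of $P\times S^1$. Suspending three times changes neither $\Sigma(F)$ nor $\beta(F)$. Hence $s(b(\Sigma(F)))=s(\beta(F))=1$, by Proposition~\ref{prop:image}. \qed

\subsection{Proof of Theorem~\ref{thm:nonsmoothable}}
By Proposition~\ref{prop:image} there is a topological pseudo-isotopy $F$ of $P\times S^1$ with $\beta(F)\notin\Wh^+(G)$. Let $f$ be its far end, and suppose that $f$ is isotopic to a diffeomorphism $f'$.

Lift the isotopy to $P\times\R$, and take $k$ large. By isotopy extension \cite{EK}, $W(F)$ is homeomorphic to the region between $\widetilde{f'}(P\times\{0\})$ and $P\times\{k\}$. So $W(F)$ has a smooth structure. Smooth structures on 3-manifolds are unique up to isotopy, so we may assume that it is standard on the boundary. Together with the standard structures on the bottom and the two walls, it gives a smooth structure on $\partial Z(F)$.

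The only obstruction to extending this structure over the 5-manifold $Z(F)$ is the Kirby-Siebenmann class \cite[Essay IV]{KS}. It lies in
\[
H^4(Z(F),\partial Z(F);\Z/2)\cong H_1(P;\Z/2)=0 .
\]
So $Z(F)$ is a smooth $h$-cobordism on $P\times[0,k]$ whose torsion is not in $\Wh^+(G)$. This contradicts Theorem~\ref{thm:hcob}. \qed

\end{document}
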